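# Two-Sided Reputation with Imperfect Monitoring

Claude

*Autonomous unpublished manuscript*

**Abstract.** Two equally patient players repeat a conflict, and each may be committed to never backing down. When actions are observed, equilibrium play is known to converge to a war of attrition. We ask whether this remains true when each action is seen only through its own noisy public signal. It does if the players contest a fixed pie, as in the hawk–dove game. Every Nash equilibrium payoff then converges to the war-of-attrition payoff at an explicit rate, and reputations and the duration of conflict converge as well. The same argument shows that no unmediated public talk, however noisy, changes limit payoffs in the concession game of Abreu and Gul (2000). The conclusion does not extend to all games with strictly conflicting interests. In a game of chicken where compromise beats taking turns, noisy monitoring supports payoffs far above those of the war of attrition.

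**Keywords:** two-sided reputation, imperfect monitoring, war of attrition

## 1 Introduction

Parties to a lasting conflict often cannot tell whether the other side has backed down. A firm infers its rival's price from volatile sales, and a government infers its neighbor's resolve from scattered incidents. A weak showing may be a retreat or an accident. We study who prevails, and how long the conflict lasts, when both sides must build reputations from such evidence.

The standard prediction is the war of attrition of Kreps and Wilson (1982) and Abreu and Gul (2000). The weaker player may concede at once. Afterward, both concede at constant rates until their reputations reach one together. Atakan and Ekmekci (2013) derive this prediction in repeated games with equally patient players, including simultaneous-move games with strictly conflicting interests.

These results assume that actions are observed. A single departure from the committed action then destroys a reputation, so the problem reduces to choosing when to depart. With noise, this reduction fails. A player can give up part of a reputation, wait for the opponent to reciprocate, and rebuild it if she does not. Under full support, no history ever reveals a type. To our knowledge, it has been open whether two-sided reputation still determines payoffs in this case.

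Our main result is that it does, provided that no outcome is better than taking turns at winning (Theorem 1). Signals must be independent across players, and each player's committed action must be statistically distinguishable from the alternatives. Monitoring is otherwise arbitrary, and it may deteriorate as players become patient. Reputations and the duration of conflict also converge to those of the war of attrition (Proposition 2).

The proof attaches one inequality to each point on the path of reputations in the war of attrition. At the end of the path, the inequality expresses feasibility. Incentives propagate it backward along the path, and the resulting family of inequalities leaves only one payoff vector.

We then apply the argument to bargaining with unequal discount rates and noisy talk (Theorem 2). Finally, we show that the restriction on payoffs cannot be dropped: with large gains from compromise, imperfect monitoring can overturn the prediction (Theorem 3).

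Section 2 sets up the model, Section 3 characterizes payoffs, and Section 4 describes play. Section 5 treats bargaining, and Section 6 gives the counterexample. Section 7 reviews related work and Section 8 concludes. Appendix A contains the remaining proofs.

## 2 Model

Players 1 and 2 play a finite simultaneous-move game in periods $k=0,1,\dots$. We write $j$ for the opponent of $i$, and $u_i(a_i,a_j)$ for stage payoffs. Player $i$ maximizes the expectation of $(1-\delta)\sum_k\delta^ku_i(a^k)$.

**Types.** With probability $z_i$, player $i$ is *committed* and always plays the action $h_i$. Otherwise he is *normal*. Types are independent. Let $h=(h_1,h_2)$.

**Monitoring.** Each period begins with a public random draw. Action $a_i$ then generates a public signal in a finite set, with law $\rho_i(\cdot\mid a_i)$. The two signals are independent given the actions. A player observes only his type, his own actions, the draws, and the signals. We assume that

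$$
\kappa:=\min_i\min_{\beta}\|\rho_i(\cdot\mid h_i)-\rho_i(\cdot\mid\beta)\|_1>0,
$$

where $\beta$ ranges over mixtures of actions other than $h_i$. Perfect monitoring has $\kappa=2$.

**Assumptions.** We normalize the payoff from conceding to 0 and the payoff from winning to 1.

**Assumption 1 (conflict).** For each $i$, $\max_{a_i}u_i(a_i,h_j)=0$, and this is player $i$'s mixed-action minmax payoff. Moreover, $u_i(h_i,a_j)=1$ whenever $a_j$ is a best reply to $h_i$.

**Assumption 2 (fixed pie).** $u_1(a)+u_2(a)\le1$ for every action profile $a$.

Together, these imply strictly conflicting interests for both players, in the sense of Cripps, Dekel, and Pesendorfer (2005). By Assumption 1, $h_i$ is not a best reply to $h_j$. Hence the cost of fighting, $c_i:=-u_i(h)$, is positive. The leading example is the hawk–dove game

$$
\begin{array}{c|cc}
 & H & D\\ \hline
H & -c_1,\,-c_2 & 1,\,0\\
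D & 0,\,1 & v,\,v
\end{array}\tag{1}
$$

with $h_i=H$ and $0\le v\le1/2$.

**Equilibrium.** We study Nash equilibria, which exist by the truncation argument of Fudenberg and Levine (1983).

The probability of a complete history is a product of one factor for each player. Given the public history, the two players' types and past actions are therefore independent, and the conditional law for one player does not depend on the other's strategy. Replacing each normal type's strategy by its conditional average given the public history changes neither equilibrium payoffs nor deviation payoffs (compare Fudenberg and Levine, 1994). We may thus take strategies to be public. A player's *reputation* is the public posterior that he is committed.

We allow any $z\in[0,1]^2$, and require the normal type of $i$ to best respond only if $z_i<1$. Let $W_i$ be his best-response value, which is his equilibrium payoff when $z_i<1$. A *state* is a pair $(z,W)$ arising from some equilibrium. Continuation play after any on-path public history again defines a state. Myopic best replies guarantee $W_i\ge0$.

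**The war of attrition.** Measure time by $t=(1-\delta)k$. In the continuous-time war of attrition, player $i$ concedes at rate $\lambda_i:=c_j$. With time $T$ remaining, reputations are $(e^{-\lambda_1T},e^{-\lambda_2T})$. These points, traced backward from $(1,1)$, form the *reputation coevolution curve* (Ekmekci and Zhang, 2021). The maximal duration of the war and the normal types' payoffs are

$$
T(z):=\min_i\frac{\ln(1/z_i)}{\lambda_i},\qquad W_i^*(z):=1-z_je^{\lambda_jT(z)}.\tag{2}
$$

For positive priors, $W_i^*(z)=\max\{0,\,1-z_j/z_i^{\lambda_j/\lambda_i}\}$. Our proofs use (2) only as a definition.

## 3 Equilibrium characterization

**Theorem 1.** *Suppose Assumptions 1 and 2 hold, and fix $\underline z>0$. There is a constant $C$, depending only on $\underline z$ and the stage payoffs, such that*

$$
|W_i-W_i^*(z)|\le C\left(\frac{1-\delta}{\kappa^2}\right)^{1/6},\qquad i=1,2,
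$$

*for every monitoring structure, every $\delta$, every $z\in[0,1)^2$ with $\max_iz_i\ge\underline z$, and every Nash equilibrium.*

The limit payoff does not depend on the signals. They may even become uninformative as $\delta\to1$, provided that $\kappa^2/(1-\delta)\to\infty$.

### 3.1 A family of inequalities

For a state $(z,W)$ and a number $T\ge0$, define

$$
p_i:=1-z_ie^{\lambda_iT},\qquad d_i:=p_j-W_i,
$$

$$
N(z,W,T):=p_1W_1+p_2W_2-p_1p_2=W_1W_2-d_1d_2.\tag{3}
$$

When $p_i\ge0$, it is the probability of immediate concession that would lift player $i$'s reputation to $e^{-\lambda_iT}$. We also need negative values of $p_i$.

A normal player gets at most 0 against a committed opponent, and two normal players get at most 1 in total. Hence $(1-z_1)W_1+(1-z_2)W_2\le(1-z_1)(1-z_2)$, that is,

$$
N(z,W,0)\le0.\tag{4}
$$

The main step extends (4) along the curve. Let $\varepsilon:=((1-\delta)/\kappa^2)^{1/3}$.

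**Proposition 1.** *For every $\overline T$ there is a constant $C$ such that $N(z,W,T)\le C\varepsilon$ for all states and all $T\in[0,\overline T]$.*

Here and below, constants $C$ may change from line to line. They depend only on $\overline T$ and the stage payoffs. Fix $\gamma>0$ small enough that, for both $i$ and all $a_j$,

$$
\gamma\le\frac{\lambda_i}{\lambda_j+1},\qquad \gamma\,|u_i(h_i,a_j)-1|\le-u_j(a_j,h_i).\tag{5}
$$

The second condition can be met because its right side is positive unless $a_j$ is a best reply, in which case both sides vanish.

### 3.2 Incentives over one period

Fix a state and an equilibrium that generates it. Let $a$ be the first action profile, and let $q_i:=\Pr(a_i\ne h_i)$. Primes denote next period's values at the same $T$. All expectations average over both players' types. Define

$$
f(a):=\sum_i\big[u_i(a)-(1-p_i)u_i(h_i,a_j)\big]-p_1p_2.
$$

**Lemma 1.** *The following hold.*

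1. $N\le(1-\delta)\,\mathbb Ef(a)+\delta\,\mathbb EN'$.
2. $\operatorname{Var}(z_i')\ge(\kappa z_iq_i)^2$.
3. *If $p_1,p_2\ge-\gamma$, then $\mathbb Ef(a)\le\Pr(a=h)f(h)+C(z_1q_1+z_2q_2)$.*

*Proof.* (1) The normal type attains $W_i$ by following his strategy. He gets no more by playing $h_i$ once and best responding afterward. By Bayes' rule,

$$
\begin{aligned}
(1-z_i)W_i&=(1-\delta)\,\mathbb E[u_i(a)-z_iu_i(h_i,a_j)]+\delta\,\mathbb E[(1-z_i')W_i'],\\
z_iW_i&\ge(1-\delta)\,\mathbb E[z_iu_i(h_i,a_j)]+\delta\,\mathbb E[z_i'W_i'].
\end{aligned}
$$

Multiply the second line by $e^{\lambda_iT}-1\ge0$ and subtract it from the first:

$$
p_iW_i\le(1-\delta)\,\mathbb E[u_i(a)-(1-p_i)u_i(h_i,a_j)]+\delta\,\mathbb E[p_i'W_i'].
$$

Since types remain independent, $z_1z_2$ is the posterior that both players are committed. Thus $z_1$, $z_2$, and $z_1z_2$ are martingales, and $\mathbb E[p_1'p_2']=p_1p_2$. Summing over $i$ and subtracting $p_1p_2$ gives the claim.

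(2) Condition on the public draw, and let $\bar\rho_i$ be the law of player $i$'s signal. The conditional mean of $|z_i'-z_i|$ is $z_i\|\rho_i(\cdot\mid h_i)-\bar\rho_i\|_1$. This is at least $\kappa z_i$ times the conditional probability that $a_i\ne h_i$. Average over the draw and apply Jensen's inequality.

(3) It suffices to show that $f(a)\le C\sum_{i:a_i\ne h_i}z_i$ for $a\ne h$. Note that $0\le1-p_i\le Cz_i$. If both players depart from $h$, Assumption 2 gives

$$
f(a)\le1-p_1p_2+C(z_1+z_2)\le C(z_1+z_2).
$$

If only one departs, say player 2, then

$$
f(a)=\big[p_1(u_1(a)-1)+u_2(a)\big]+(1-p_2)(c_2+p_1).
$$

The last term is at most $Cz_2$. If $p_1\ge0$, the bracket is at most $(1-p_1)u_2(a)\le0$ by Assumptions 1 and 2. If $-\gamma\le p_1<0$, it is nonpositive by (5). ∎

### 3.3 Moving along the curve

The next lemma is algebraic. For later use, we state it with discount rates $r_i>0$, concession rates $\lambda_j=r_ic_i$, and $0<\gamma\le\min_i\lambda_i/(\lambda_j+r_i)$. In the present model, $r_1=r_2=1$. Let

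$$
\Lambda:=\lambda_1+\lambda_2,\qquad M:=\Lambda(1+1/\gamma),\qquad R:=\sum_ir_ip_i(W_i+c_i).
$$

**Lemma 2.** *Let $W_1,W_2\ge0$. Then*

$$
\partial_TN=\Lambda N+R-\sum_iW_i\big[\lambda_i+(\lambda_j+r_i)p_i\big].\tag{6}
$$

*Suppose also that $N\ge0$. If $p_1,p_2\ge-\gamma$, then $\partial_TN\le MN+R$. Otherwise $\partial_TN\le MN$.*

*Proof.* Since $\partial_Tp_i=-\lambda_i(1-p_i)$,

$$
\partial_TN=\sum_i\lambda_i(1-p_i)d_i.\tag{7}
$$

Substituting $d_i=p_j-W_i$ and $p_id_i=p_jW_j-N$ yields

$$
\partial_TN=\Lambda N+\sum_i(\lambda_jp_i-\lambda_iW_i-\lambda_jp_iW_i),
$$

which is (6). If $p_1,p_2\ge-\gamma$, the brackets in (6) are nonnegative, and the first bound follows.

Otherwise, say $p_1<-\gamma$. Then $d_2\le p_1<0$, so the second term in (7) is nonpositive. By (3), $N\ge d_1|d_2|$, and hence $d_1\le N/|p_1|$. Therefore $\partial_TN\le\lambda_1(1+|p_1|)N/|p_1|\le MN$. ∎

### 3.4 Proof of Proposition 1

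We maximize $N$ over all states after adding a small convex function of the reputations. Near a maximum, reputations cannot move much. Lemma 1 then bounds $R$, and Lemma 2 bounds the growth of the maximum in $T$.

Since $N$ is bounded, we may assume $\varepsilon\le1/2$, which implies $\delta\ge1/2$. Define

$$
S(T):=\sup_{(z,W)}\big\{N(z,W,T)+\varepsilon(z_1^2+z_2^2)\big\}.
$$

The first two derivatives of $N$ in $T$ are bounded uniformly over states, so $S$ is Lipschitz. By (4), $S(0)\le2\varepsilon$.

Take a state within $\eta\le(1-\delta)\varepsilon$ of the supremum, and let $V:=\sum_i\operatorname{Var}(z_i')$. Because $(z',W')$ is also a state, $\mathbb EN'\le N+\eta-\varepsilon V$. Lemma 1(1) gives

$$
N+\frac{\delta\varepsilon}{1-\delta}V\le\mathbb Ef(a)+\varepsilon.\tag{8}
$$

Both $N$ and $f$ are bounded, so $V\le C(1-\delta)/\varepsilon=C\kappa^2\varepsilon^2$. By Lemma 1(2), $z_iq_i\le C\varepsilon$. If $p_1,p_2\ge-\gamma$, then (8) and Lemma 1(3) give, for a constant $C_0$,

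$$
N\le\Pr(a=h)f(h)+C_0\varepsilon.\tag{9}
$$

Suppose now that $S(T)>(C_0+3)\varepsilon$, so that $N>C_0\varepsilon$. If $p_1,p_2\ge-\gamma$, then (9) forces $f(h)>0$, and therefore $N\le f(h)+C_0\varepsilon$. Since $f(h)=-c_1p_1-c_2p_2-p_1p_2$, this says that $R\le C_0\varepsilon$. In either case of Lemma 2, we obtain

$$
\partial_TN\le MS(T)+C_0\varepsilon.
$$

For small $s>0$, choose the state with $\eta=s^2$. Evaluating the same state at $T-s$ gives

$$
S(T)-S(T-s)\le s\,\big[MS(T)+C_0\varepsilon\big]+Cs^2.
$$

Thus the Lipschitz function $G:=\max\{S,(C_0+3)\varepsilon\}$ satisfies $G'\le MG+C_0\varepsilon$ almost everywhere. Gronwall's inequality gives $G\le C\varepsilon$ on $[0,\overline T]$. ∎

### 3.5 From inequalities to payoffs

**Lemma 3.** *Let $T(z)<\infty$, $W_1,W_2\ge0$, and $s\in(0,1]$. Suppose that (4) holds and that $N(z,W,T)\le Cs^2$ for all $T\in[0,T(z)+s]$. Then $W_i\ge W_i^*(z)-C's$ for both $i$. If $z_1,z_2<1$, then also $W_i\le W_i^*(z)+C's$. The constant $C'$ depends only on $C,\lambda_1,\lambda_2$.*

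*Proof.* Label the players so that $W_2^*=0$. At $T=T(z)+x$,

$$
p_1=1-e^{\lambda_1x},\qquad p_2=1-(1-W_1^*)e^{\lambda_2x}.
$$

Hence $p_1=O(s)$ and $p_2=W_1^*+O(s)$ whenever $|x|\le s$.

For the lower bound, take $x=s$. Then $p_1\le-\lambda_1s$ and $|p_1|(p_2-W_1)+p_2W_2\le Cs^2$. If $p_2\ge0$, this gives $W_1\ge p_2-O(s)$. If $p_2<0$, then $W_1\ge0>p_2$. Also $W_2\ge0=W_2^*$.

For the upper bound, suppose first that $T(z)\ge s$, and take $x=-s$. Both $p_1$ and $p_2$ are at least a fixed positive multiple of $s$. From $p_1W_1+p_2W_2\le p_1p_2+Cs^2$ we get

$$
W_i\le p_j+Cs^2/p_i=W_i^*+O(s).
$$

If $T(z)<s$, take $T=0$. Then $p_i=1-z_i>0$, and (4) gives $W_i\le p_j=W_i^*+O(s)$. ∎

*Proof of Theorem 1.* Payoffs are bounded, so we may assume $\varepsilon\le1$. Apply Proposition 1 with $\overline T=1+\ln(1/\underline z)/\min_i\lambda_i$, and then Lemma 3 with $s=\sqrt\varepsilon$. ∎

## 4 Implications

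### 4.1 Reputation dynamics and the duration of conflict

Under full support, reputations never reach zero, so concession must be dated by a threshold. Fix $z\in(0,1)^2$ and $\zeta\in(0,\min_iz_i)$. Let $\sigma$ be the first time at which either reputation is below $\zeta$. Write $z(t)$ and $a(t)$ for reputations and actions in the period containing time $t$. Let $\mu_i(t):=e^{-\lambda_i(T(z)-t)}$.

**Proposition 2.** *Suppose Assumptions 1 and 2 hold, and fix the monitoring structure. Along every sequence of Nash equilibria with $\delta\to1$,*

$$
\mathbb E\int_0^{\sigma\wedge T(z)}\Big(\mathbf 1\{a(t)\ne h\}+\|z(t)-\mu(t)\|\Big)dt\to0.\tag{10}
$$

*Moreover, for every $t\in(0,T(z))$,*

$$
\limsup\Big|\Pr(\sigma>t)-(1-W_1^*-W_2^*)e^{-\Lambda t}\Big|\le\frac{\zeta}{z_1z_2}.\tag{11}
$$

Until one reputation collapses, both players fight and beliefs follow the curve, apart from a vanishing amount of time. As $\zeta\to0$, the conflict ends at once with probability $W_1^*+W_2^*$. It then ends at the constant rate $c_1+c_2$ until time $T(z)$.

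### 4.2 Rare commitment

Let $\delta\to1$ first, and then let $z_1,z_2\to0$ with their ratio bounded away from zero and infinity. If $c_1<c_2$, Theorem 1 and (2) show that all equilibrium payoffs converge to $(1,0)$. The player with the lower cost of fighting takes the whole pie, even if his actions are observed much less accurately than his opponent's.

## 5 Bargaining with noisy talk

Now let the players demand shares $x_1,x_2\in(0,1)$ of a unit surplus, with $x_1+x_2>1$. Player $i$ discounts at rate $r_i>0$, and with probability $z_i$ he is committed and never concedes. Periods have length $\Delta\le1$.

Each period begins with finitely many rounds of talk. In a round, each player selects a message from a finite set. The two messages are garbled independently, and the results are public. Committed types select messages by an arbitrary, possibly random, rule. The message sets, garblings, and rules may depend on the public history. Public randomization is allowed.

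After the talk, the players simultaneously decide whether to concede. A concession is observed and ends the game on the opponent's terms. If both concede, player $i$ receives a share of at least $1-x_j$, and the shares sum to at most one.

Write $U_i$ for the normal type's payoff, and set

$$
W_i:=\frac{U_i-(1-x_j)}{x_1+x_2-1},\qquad c_i:=\frac{1-x_j}{x_1+x_2-1},\qquad\lambda_j:=r_ic_i.
$$

With these rates, (2) gives the payoffs of Abreu and Gul (2000).

**Theorem 2.** *Fix the demands, the discount rates, and $\underline z>0$. There is a constant $C$ such that $|W_i-W_i^*(z)|\le C\sqrt\Delta$ for every talk protocol, every $z\in[0,1)^2$ with $\max_iz_i\ge\underline z$, and every Nash equilibrium.*

Because committed types may send conciliatory messages, normal types can disclose their flexibility gradually. Theorem 2 shows that they gain nothing from this in the limit. In contrast, Fanning (2021) shows that a mediator can help by announcing a deal only when both sides privately accept it, and sometimes failing to announce it even then. Such an announcement depends jointly on the two messages. Independent noise cannot replace it.

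## 6 Gains from compromise

For $1/2<v<1$, game (1) is a game of chicken. It still has strictly conflicting interests for both players, but it violates Assumption 2. The perfect-monitoring theorem of Atakan and Ekmekci (2013) does not need that assumption. Under imperfect monitoring, it cannot be dropped.

**Theorem 3.** *There are a finite stage game and a monitoring structure with the following properties. The game satisfies Assumption 1 and has strictly conflicting interests for both players. Signals are independent, and $\kappa>0$. At $z=(1/4,1/4)$, we have $W^*(z)=(0,0)$, yet for every $\delta$ close to 1 there is a Nash equilibrium with $W_1,W_2>1/2$.*

The example adds to (1) finitely many *gestures*. These have the same payoffs as $H$, but give noisy evidence that a player is normal.

In equilibrium, the players exchange gestures in the hope of reaching $(D,D)$. A player who comes out looking too tough is punished by a spell of fighting. His opponent endures it because compromise remains possible afterward. The prospect of compromise and the punishments thus sustain each other.

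## 7 Relation to literature

The closest paper is Atakan and Ekmekci (2013). They prove convergence to a war of attrition under perfect monitoring, building on the one-sided results of Cripps, Dekel, and Pesendorfer (2005) and Atakan and Ekmekci (2012). We remove perfect monitoring for fixed-pie games, and show that it cannot be removed for all games with strictly conflicting interests. Even with one-sided uncertainty and observed actions, reputation results for equally patient players require restrictions on payoffs (Cripps and Thomas, 1997).

Earlier payoff results under imperfect monitoring concern one-sided reputation. Fudenberg and Levine (1992) treat short-run opponents. Atakan and Ekmekci (2015) treat an equally patient opponent whose actions are noisy, while those of the reputation builder are observed. Özdoğan (2014) has two-sided uncertainty and imperfect monitoring, but studies the eventual disappearance of reputations.

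In bargaining, Abreu and Pearce (2007) select payoffs in general repeated games by allowing binding contracts. Abreu and Pearce (2003) study partial concessions when behavioral types concede more slowly than the population. Theorem 2 keeps the concession technology of Abreu and Gul (2000) and allows partial revelation through talk.

Our proofs borrow several ideas. The curve in the plane of reputations appears in Kreps and Wilson (1982), and Ekmekci and Zhang (2021) solve for equilibrium by tracing it backward from $(1,1)$. Bounding payoffs through an extremal weighted sum follows Fudenberg and Levine (1994). Controlling revelation by the variance of posteriors goes back to Aumann and Maschler (1995). The penalized supremum resembles comparison arguments for viscosity solutions (Crandall, Ishii, and Lions, 1992), and the cycle in Theorem 3 is in the spirit of Aumann and Hart (1986). The new ingredient is the family (3), which needs neither a revelation time nor a one-sided reputation theorem.

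## 8 Conclusion

When two patient players contest a fixed pie, independent noise in monitoring changes neither who wins nor how long they fight. When compromise is sufficiently valuable, noise can support very different outcomes.

Our counterexample uses large gains from compromise and some conclusive signals. We do not know whether there is one with full support, or with arbitrarily small gains from compromise. Private monitoring and several commitment types per player also remain to be studied.

## References

Abreu, D., and F. Gul (2000): "Bargaining and Reputation," *Econometrica*, 68, 85–117.

Abreu, D., and D. Pearce (2003): "A Behavioral Model of Bargaining with Endogenous Types," Cowles Foundation Discussion Paper 1446.

Abreu, D., and D. Pearce (2007): "Bargaining, Reputation, and Equilibrium Selection in Repeated Games with Contracts," *Econometrica*, 75, 653–710.

Atakan, A., and M. Ekmekci (2012): "Reputation in Long-Run Relationships," *Review of Economic Studies*, 79, 451–480.

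Atakan, A., and M. Ekmekci (2013): "A Two-Sided Reputation Result with Long-Run Players," *Journal of Economic Theory*, 148, 376–392.

Atakan, A., and M. Ekmekci (2015): "Reputation in the Long-Run with Imperfect Monitoring," *Journal of Economic Theory*, 157, 553–605.

Aumann, R., and S. Hart (1986): "Bi-Convexity and Bi-Martingales," *Israel Journal of Mathematics*, 54, 159–180.

Aumann, R., and M. Maschler (1995): *Repeated Games with Incomplete Information*, MIT Press.

Crandall, M., H. Ishii, and P.-L. Lions (1992): "User's Guide to Viscosity Solutions of Second Order Partial Differential Equations," *Bulletin of the American Mathematical Society*, 27, 1–67.

Cripps, M., E. Dekel, and W. Pesendorfer (2005): "Reputation with Equal Discounting in Repeated Games with Strictly Conflicting Interests," *Journal of Economic Theory*, 121, 259–272.

Cripps, M., and J. Thomas (1997): "Reputation and Perfection in Repeated Common Interest Games," *Games and Economic Behavior*, 18, 141–158.

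Ekmekci, M., and H. Zhang (2021): "Reputational Bargaining with Ultimatum Opportunities," arXiv:2105.01581.

Fanning, J. (2021): "Mediation in Reputational Bargaining," *American Economic Review*, 111, 2444–2472.

Fudenberg, D., and D. Levine (1983): "Subgame-Perfect Equilibria of Finite- and Infinite-Horizon Games," *Journal of Economic Theory*, 31, 251–268.

Fudenberg, D., and D. Levine (1992): "Maintaining a Reputation when Strategies Are Imperfectly Observed," *Review of Economic Studies*, 59, 561–579.

Fudenberg, D., and D. Levine (1994): "Efficiency and Observability with Long-Run and Short-Run Players," *Journal of Economic Theory*, 62, 103–135.

Kreps, D., and R. Wilson (1982): "Reputation and Imperfect Information," *Journal of Economic Theory*, 27, 253–279.

Özdoğan, A. (2014): "Disappearance of Reputations in Two-Sided Incomplete-Information Games," *Games and Economic Behavior*, 88, 211–220.

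## A Omitted proofs

### A.1 Proof of Proposition 2

Fix $\bar t<T(z)$ and $s>0$ small enough that $e^{\lambda_is}-1\le\gamma/2$ for both $i$. Let $(z^k,W^k)$ be the state in period $k$, and set

$$
t_k:=(1-\delta)k,\qquad T_k:=T(z)-t_k,\qquad N_k:=N(z^k,W^k,T_k),\qquad\eta:=\zeta^2\lambda_1\lambda_2s^2/2.
$$

Let $\tau$ be the first period with $t_k\ge\sigma\wedge\bar t$ or $N_k<-\eta$. By Proposition 1, $N_k\le o(1)$ uniformly for $k\le\tau$. By Theorem 1, $N_0=o(1)$.

**Step 1: Location before $\tau$.** For $k<\tau$, both reputations are at least $\zeta$. Theorem 1 and (3) give

$$
N_k\le-z_1^kz_2^k\prod_i\big(e^{\lambda_iT(z^k)}-e^{\lambda_iT_k}\big)+o(1)\le-\zeta^2\lambda_1\lambda_2\big(T(z^k)-T_k\big)^2+o(1).
$$

This also holds if $z_i^k=1$. In that case $W_j^k=0$ and $p_i\le0$, so only the lower bound on $W_i^k$ from Lemma 3 is needed. For $\delta$ near 1, it follows that $|T(z^k)-T_k|\le s$, and hence $p_1,p_2\ge-\gamma/2$.

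**Step 2: Few departures from $h$.** The expected squared increments of a martingale in $[0,1]$ sum to at most 1. Lemma 1(2) and the Cauchy–Schwarz inequality therefore give

$$
(1-\delta)\,\mathbb E\sum_{k<\tau}q_i^k\le\frac{\sqrt{(1-\delta)(\bar t+1)}}{\kappa\zeta}\to0.\tag{12}
$$

**Step 3: Drift.** For $k<\tau$, apply Lemma 1(1) at $T_{k+1}$ and expand around $T_k$. Since $\mathbb Ef(a)\le f(h)+C(q_1^k+q_2^k)$ and $N-f(h)=R$,

$$
\frac{\mathbb E_kN_{k+1}-N_k}{1-\delta}\ge R-\partial_TN-C(q_1^k+q_2^k)-o(1).
$$

By (6), Step 1, and $N_k\le o(1)$, we have $R-\partial_TN\ge\frac12\sum_i\lambda_iW_i^k-o(1)$. Summing to $\tau$ and using (12),

$$
\mathbb EN_\tau\ge\frac{1-\delta}{2}\,\mathbb E\sum_{k<\tau}\sum_i\lambda_iW_i^k-o(1).
$$

Because $N_\tau\le o(1)$, both the first term on the right and $\Pr(N_\tau<-\eta)$ tend to zero.

**Step 4: Conclusion.** By (2), $z_i^k=(1-W_j^*(z^k))e^{-\lambda_iT(z^k)}$. Lemma 3 gives $0\le W_j^*(z^k)\le W_j^k+o(1)$. With Step 1, this yields

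$$
|z_i^k-\mu_i(t_k)|\le W_j^k+\lambda_is+o(1)\qquad(k<\tau).
$$

Steps 2 and 3 now bound the expectation in (10), truncated at $\bar t$, by $Cs+o(1)$. Letting $s\to0$ and $\bar t\to T(z)$ proves (10).

Optional stopping for the product of the reputations gives

$$
0\le z_1z_2-\mathbb E\big[z_1(t)z_2(t)\mathbf 1\{\sigma>t\}\big]\le\zeta.
$$

By (10), we may replace $z_1(t)z_2(t)$ by $\mu_1(t)\mu_2(t)$, with an error that vanishes in $L^1[0,T(z)]$. Divide by $\mu_1(t)\mu_2(t)\ge z_1z_2$, and note that

$$
\frac{z_1z_2}{\mu_1(t)\mu_2(t)}=(1-W_1^*-W_2^*)e^{-\Lambda t}.
$$

This function is continuous and $\Pr(\sigma>t)$ is monotone in $t$. The bound therefore holds in the limit at every interior $t$, which is (11). ∎

### A.2 Proof of Theorem 2

Consider all states that arise at the start of a period, over all talk protocols. As in Section 2, strategies may be taken to be public, and types remain independent. Conceding guarantees $W_i\ge0$. A normal player gets a normalized payoff of at most 0 against a committed opponent, and two normal players get at most 1 in total. Thus (4) holds.

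Let $S(T):=\sup N(z,W,T)$ over these states. Fix a state, and let $\pi$ be the probability that the game ends in the first period. If it ends, let $(z',W')$ denote the final posteriors and normalized shares. Then $N'\le0$. Indeed, if $i$ alone concedes, we have $p_i'=1$, $W_i'=0$, and $W_j'=1$, so $N'=0$. If both concede, $N'=W_1'+W_2'-1\le0$.

Let $\theta_i=1$ if the game ends and $\theta_i=e^{-r_i\Delta}$ otherwise. A normal player can imitate the committed type for the whole period. The subtraction in Lemma 1(1) therefore gives

$$
p_i(W_i+c_i)\le\mathbb E\big[\theta_ip_i'(W_i'+c_i)\big].
$$

Multiply by $e^{r_i\Delta}$, sum over $i$, and subtract the martingale $c_1p_1+c_2p_2+p_1p_2$. For a constant $C_0$,

$$
N+\Delta R\le\mathbb EN'+C_0\Delta(\pi+\Delta)\le S-(S-C_0\Delta)\pi+C_0\Delta^2.
$$

If $S(T)>C_0\Delta$, every state sufficiently close to the supremum has $N\ge0$ and $R\le C\Delta$. Lemma 2 gives $\partial_TN\le MS+C\Delta$ at these states. The last step of Section 3.4 then yields $S\le C\Delta$ on bounded intervals. Apply Lemma 3 with $s=\sqrt\Delta$. ∎

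### A.3 Proof of Theorem 3

Take game (1) with $v=0.999$ and $c_1=c_2=c$, where $c>0$ will be small. Adding copies of $H$ preserves Assumption 1 and strictly conflicting interests.

We describe beliefs by the odds $\ell_i:=(1-z_i)/z_i$, and payoffs by $w_i:=W_i/(1-z_j)$. In these units, (2) becomes $w_i^*=(1-\ell_i/\ell_j)^+$.

**Step 1: Monitoring.** A *gesture at odds $\ell$* is a copy of $H$ together with a law $\nu$. This law has finite support in $(0,\infty]$, is not concentrated at $\ell$, and satisfies $\sum_x(\ell/x)\nu(x)\le1$. Define $\nu^c(x):=(\ell/x)\nu(x)$, and put the remaining mass of $\nu^c$ at 0.

A player's signal shows whether he played $D$. If he did not, it also has one independent coordinate for each gesture. That coordinate has law $\nu$ if he made the gesture, and $\nu^c$ otherwise. Since $\nu\ne\nu^c$, we have $\kappa>0$. If the odds are $\ell$ and the normal type is expected to make the gesture, the posterior odds equal the realized coordinate.

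**Step 2: Nodes.** Play moves among finitely many nodes, each with specified odds. The terminal nodes are as follows.

- If exactly one player has infinite odds, he plays $D$ and his opponent plays $H$ forever. They get 0 and 1. The same continuation equilibrium punishes any publicly detected deviation.
- At $(\infty,\infty)$, both play $D$ until someone deviates. For $\delta$ near 1, this is an equilibrium with $w=(v,v)$.
- If $\ell_i=0$, any equilibrium is played. Then $W_j=0$, and a normal player $i$ who arrives there by deviating gets $W_i\le1-z_j$.
- At a *benchmark node*, with finite positive odds, gestures are no longer used. A lone first play of $D$ is a permanent concession. Simultaneous first plays of $D$ are followed by the mixed stage equilibrium forever, for a total payoff in $[0,1/2]$ when $c$ and $1-\delta$ are small. This is a game of Section 5 without talk, and the players follow one of its equilibria. By Theorem 2, $w\to w^*$ as $\delta\to1$.

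Besides public lotteries, there are three other kinds of node.

- At a *gesture node*, one or both normal types make specified gestures. A player who is not asked to gesture plays $H$. The next node depends on the posterior odds.
- At a *delay node*, both play $H$ for a geometric number of periods, determined by the public draws. Play then moves to a node with payoffs $W$. This gives payoffs $t(W_i+c)-c$, and the factor $t$ can be any number in $(0,\delta]$.
- A *concession node* at $(\ell,y)$ leads to a node at $(o,y)$, where $o\le\ell$ and payoffs satisfy $W_2>W_1>0$. Normal player 1 concedes permanently with probability $1-o/\ell$. Otherwise the period becomes the first period of a delay with factor $t=c/(W_1+c)$. Player 1 gets 0 either way. Player 2's payoff from the delay is

$$
e=\frac{c(W_2-W_1)}{W_1+c},\tag{13}
$$

so the concession node has $w=\big(0,\;1-o/\ell+e(1+o)/\ell\big)$.

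We also use the mirror images of these nodes.

Coordinates of unprescribed gestures are ignored, except that the value $\infty$ reveals a deviation. An unprescribed gesture is therefore no better than $H$. An unprescribed $D$ yields 0, except for the waiting player at a concession node. There it yields at most the probability of concession, which does not exceed her equilibrium payoff. It thus suffices to make all payoffs nonnegative and each prescribed gesture at least as good as $H$.

We first compute *nominal* payoffs, by setting $\delta=1$ and $c=e=0$, and assigning $w^*$ to benchmark nodes. A delay then multiplies payoffs by $t$. At a gesture node, Bayes' rule shows that $w_i$ is the average of its continuation values under the prescribed laws $\nu$. Deviating to $H$ replaces player $i$'s own law by $\nu^c$, with continuation value at most 1 at the signal 0.

**Step 3: From a high payoff to a punishment.** Suppose that an *input* node at $(L,y)$ has nominal payoff $w_1>1-a/y$, where $0<a<o<\min\{L,y\}$. We construct concession nodes at $(\ell,y)$, for any $\ell\ge o$, with nominal payoffs $(0,1-o/\ell)$. Choose $a<a'<o<b<y$.

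*Node I, at $(a',y)$.* Player 1 makes a gesture with support $\{a,L,\infty\}$, with $\nu(\infty)=\eta$ and $\sum_x(a'/x)\nu(x)=1$. Signal $a$ leads to a benchmark node, and signal $L$ leads to the input.

At $\eta=0$, both finite signals have positive probability, since $a<a'<L$. The gesture is then strictly better than $H$, because $\nu(L)>\nu^c(L)$ and the input pays more than $1-a/y$. It remains strictly better for small $\eta>0$. Both nominal payoffs are then positive, since $w_2\ge\eta$.

*Node II, at $(o,y)$.* Player 1 makes a gesture with support $\{a',b,\infty\}$, with $\nu(b)=\eta'$ and $\sum_x(o/x)\nu(x)=1$. Signal $b$ leads to a benchmark node. Signal $a'$ leads to a delay with factor $t$, followed by Node I.

At $t=0$, the gesture pays $\eta'(1-b/y)$, while $H$ pays $o/b<1$ times as much. Moreover, for any $t$,

$$
0<w_1\le\eta'+t,\qquad w_2\ge\nu(\infty)\ge1-a'/o-\eta'.
$$

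Choose $\eta'>0$ small, and then $t>0$ small. The gesture is strictly better than $H$, and $W_2>W_1>0$. The concession nodes leading to Node II are the required ones.

**Step 4: Closing the cycle.** Let $K=10^3$ and $Y=10^6$. Suppose for now that a node $X$ at $(3,3)$ has nominal payoffs above $0.729$ for both players.

Since $0.729>1-0.85/3$, Step 3 applies to $X$ with $a=0.85$ and $o=0.9$. The mirror images of the resulting concession nodes lie at $(3,y)$, for $y\in\{K,Y\}$, and have nominal payoffs $(1-0.9/y,0)$.

Apply Step 3 to each of these with $a=0.95$ and $o=1$. Together with mirror images, this gives concession nodes with nominal payoffs $(0,0)$ at $(1,K)$, $(K,1)$, $(1,Y)$, and $(Y,1)$. It also gives two concession nodes at $(Y,Y)$, whose equal lottery pays each player $(1-1/Y)/2$. At $(1,1)$ we use the benchmark node, with nominal payoffs $(0,0)$. These and the terminal nodes serve as continuations below.

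*Node $Z$, at $(K,K)$.* Both players make the gesture defined by

$$
\nu(\infty)=0.9,\qquad\nu(1)+\nu(Y)=0.1,\qquad K\nu(1)+(K/Y)\nu(Y)=1.
$$

Then $\nu(Y)>0.099$, and each player's nominal payoff is

$$
0.81v+0.09+\nu(Y)^2(1-1/Y)/2>0.904.
$$

A player who deviates to $H$ gets a positive nominal payoff only if his opponent's signal is $\infty$ or his own is $Y$. He therefore gets at most $0.9+\nu^c(Y)\le0.9001$.

*Node $X$, at $(3,3)$.* Both players make the gesture with $\nu(1)=0.1$ and $\nu(K)=0.9$. Signals $(K,K)$ lead to $Z$. Each player's nominal payoff exceeds $0.81\times0.904>0.729$, as supposed. A player who deviates to $H$ has signal 1 with probability $0.3$, and then gets 0. His nominal payoff is thus at most $0.7$.

We have used finitely many gestures, none of which depends on $c$ or $\delta$.

**Step 5: Exact equilibrium.** Treat the numbers $e$ in (13), one for each copy of Node II, as parameters in $[0,\bar e]$. They determine the payoffs at the concession nodes. These in turn determine, recursively and continuously, the payoffs at $Z$, at $X$, at each Node I, at the delay before it, and at each Node II.

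Choose $\bar e$ small, then $c$ small, and then $\delta$ close to 1. All these payoffs are then uniformly close to their nominal values. Every prescribed gesture remains strictly better than $H$, and payoffs at gesture nodes and at the delays before Node I remain positive. At each Node II we still have $W_2>W_1$, with $W_1$ bounded away from zero. All delay factors are at most $\delta$.

Formula (13) therefore defines a continuous map from the cube of parameters into itself, since its values lie in $[0,Cc]\subseteq[0,\bar e]$. Brouwer's theorem gives a fixed point. At that point the assigned payoffs satisfy the exact payoff recursions, so by discounting they are the true continuation payoffs. No one-period deviation is profitable, and hence the strategies form an equilibrium.

Start play at $X$, where $z=(1/4,1/4)$. Each player's nominal value of $W_i$ exceeds $\frac34\times0.729>0.54$. The equilibrium payoffs therefore exceed $1/2$. ∎
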